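\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\Ex{\mathbb E}
\newcommand\calL{\mathcal L}
\newcommand\calN{\mathcal N}
\newcommand\calC{\mathcal C}
\newcommand\calB{\mathcal B}
\newcommand\calE{\mathcal E}
\newcommand\calG{\mathcal G}
\newcommand\calH{\mathcal H}
\newcommand\M{\mathbf M}
\newcommand\F{\mathbf F}
\newcommand\eps{\varepsilon}
\newcommand\pl{\mathrm{pl}}
\newcommand\core{\psi^{\mathrm{core}}}
\newcommand\curl{\operatorname{curl}}
\newcommand\Div{\operatorname{div}}
\newcommand\val{\operatorname{val}}
\newcommand\Err{\operatorname{Err}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
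\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE A discrete crystal model in three dimensions:\\[1mm]
core energy and renormalized energy of dislocations}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}{0.85\textwidth}
We compute the energy of a dislocation network in a three-dimensional harmonic lattice with crystallographic slip, up to an error that vanishes with the lattice spacing. The energy is the sum of the logarithmically divergent line tension, a nonlocal renormalized elastic energy, and the line integral of a finite core energy, which depends on the interatomic interactions. The slip is not required to be dilute. The limiting lines must satisfy Frank's rule and be stable against changes of direction, as is the case for all loops with a shortest Burgers vector in an elastically isotropic crystal with nonnegative Poisson ratio. The main step is a lower bound with bounded error for arbitrary configurations that carry a given Burgers vector across a slab.
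\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Mesoscale simulations of plasticity assign two energies to a dislocation network. One is a regularized linear-elastic energy, which is nonlocal. The other is the line integral of a \emph{core energy}, a function of the Burgers vector and of the line direction that is fitted to atomistic calculations \cite{HSRC20,BCAB21}. This practice presupposes that the energy of a crystal admits such a decomposition, with an error smaller than each of its terms. Here we prove that it does for a three-dimensional lattice model.

The variational theory in three dimensions has so far been confined to the leading order. For well-separated dislocations, linear elasticity regularized on a scale $\eps$ and divided by $\log(1/\eps)$ converges to a relaxed line-tension energy \cite{CGO15,CGM23}. Conti, Garroni and Ortiz \cite{CGO24} obtained the same limit, again assuming diluteness, from a variant of the lattice theory of Ariza and Ortiz \cite{AO05}. The limit depends on the lattice energy only through the elastic constants. Neither the core nor the interaction between distant lines appears in it, and its relative error is of order $1/\log(1/\eps)$ at best. Finer asymptotics have been studied for prescribed curves in continuum elasticity \cite{FGW21,vM21,Ste26}, where the dislocation is not free to relax.

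More is known in two dimensions. Following the work of Bethuel, Brezis and H\'elein on vortices \cite{BBH94}, renormalized energies were derived for semidiscrete dislocations in \cite{CL05} and for lattice models in \cite{ADGP14,BCGO24}. Atomistic cores of straight dislocations were analyzed in \cite{HO14,EOS16}, and the separation of edge dislocations was dispensed with at leading order in \cite{DGP12,Gin19}. In three dimensions, expansions to order one are available for the Ginzburg--Landau functional \cite{CJ17,RSS25}. There the isotropy of the energy allows one to use the planar lower bounds of Jerrard and Sandier \cite{Jer99,San98} on slices.

Our main result, Theorem~\ref{thm:main}, concerns the model of \cite{CGO24} in the whole space. Let $\gamma$ be a network of $C^2$ arcs whose Burgers vectors $b$ and tangents $t$ are stable in the sense of Definition~\ref{def:stable}. We minimize the lattice energy $F_\eps$ over \emph{all} slips whose dislocation measure is close to that of $\gamma$ in a weak norm, and find
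\begin{equation}\label{eq:intro}
\inf F_\eps=\log\frac1\eps\int_\gamma\psi(b,t)\,d\calH^1+W(\gamma)+\int_\gamma\core(b,t)\,d\calH^1+o(1).
\end{equation}
Here $\psi$ is the classical line tension and $W$ is the finite part of the elastic energy of $\gamma$. The core energy $\core$ is given by a three-dimensional cell problem on the lattice, for rational and irrational directions alike. The expansion is the same for every tolerance between a large multiple of $\eps$ and a fixed negative power of $\log(1/\eps)$. Below the tolerance the lines may oscillate, dissociate, emit loops or form walls.

The difficulty is to show that $\core>-\infty$. A leading-order result tolerates an error $o(1)$ on each dyadic scale, whereas here the errors must be summable over all scales. Slicing does not yield the correct constant, because the energy is anisotropic and does not control rotations. The substitute is Theorem~\ref{thm:slab}: any configuration that carries $b$ across a slab stores at least $\psi(b,t)\log R-C$ per unit length in wavelengths below $R$.

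Its proof has three parts. First, we measure coarse-grained dislocations with the concave weight $|b|^{3/4}$. Walls of dislocations, which have no far field, become cheap in this measure, and the Ces\`aro--Volterra formula then gives an estimate that is linear in the energy. Random grids were used for vortices in \cite{ABO05}, and concave weights are familiar from flat chains and branched transport \cite{Whi99,Xia03}. Second, a stopping-time argument in the spirit of \cite{Jon90,DS93} follows a single strand through the scales. Its errors are quadratic in the change of direction and telescope. The underlying principle, that a line cannot have microstructure on many scales, was used for planar slip by Conti, Garroni and M\"uller \cite{CGM11}. Third, configurations with several strands are reduced to single strands by an induction over the Burgers vectors.

Several questions are left open. We treat neither boundaries nor anharmonic interactions. Some stability hypothesis is needed, since the leading coefficient in \cite{CGO24} is a relaxation of $\psi$ that can be strictly smaller, and we do not identify the next term in that case. Some quantitative closeness to $\gamma$ is needed too, since a displacement of size $\delta$ can change the first term of \eqref{eq:intro} by $\delta\log(1/\eps)$, but our power of the logarithm is presumably far from optimal. Finally, we show that $\core$ is locally bounded and upper semicontinuous, but not that it is continuous.

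Section~\ref{sec:model} describes the model, and Section~\ref{sec:scales} decomposes its energy into scales. The lower bound across a slab is proved in Section~\ref{sec:slab}. In Section~\ref{sec:main} we define the core energy, and state and prove the expansion.

\section{The discrete model}\label{sec:model}

\subsection{Kinematics and energy}
Let $\calL\subset\R^3$ be a Bravais lattice with basis $a_1,a_2,a_3$ and cell of unit volume. We fix a finite set of bonds $\calN=-\calN\subset\calL\setminus\{0\}$ containing the $a_i$, and a finite cluster $\calC\subset\calL$. A \emph{strain} is a map $\xi:\calL\times\calN\to\R^3$ with $\xi(x,h)=-\xi(x+h,-h)$. Examples are $du(x,h):=u(x+h)-u(x)$ and $\xi^A(x,h):=Ah$ for $A\in\R^{3\times3}$. The cluster energy $E_\calC$ is a nonnegative quadratic form in the strains of the bonds with both ends in $\calC$. We set
\[
E[\xi]:=\sum_{x\in\calL}E_\calC[\xi(x+\cdot,\cdot)],\qquad \tfrac12\C A\cdot A:=E_\calC[\xi^A],
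\]
and assume:
\begin{itemize}
\item[(H1)] $\calC$ contains the vertices of a cell and, for each $h\in\calN$, a path with steps $\pm a_i$ whose endpoints differ by $h$.
\item[(H2)] $E_\calC[\xi]=0$ if and only if $\xi=\xi^S$ on the cluster for some skew-symmetric $S$.
\end{itemize}
Let $\calB\subseteq\calL$ be the group of Burgers vectors. A \emph{plastic strain} $\xi^\pl$ is any finitely supported $\calB$-valued strain. Its energy at lattice spacing $\eps$ is
\begin{equation}
F_\eps[\xi^\pl]:=\eps\,\inf\{E[du-\xi^\pl]: u:\calL\to\R^3\text{ finitely supported}\}.
\end{equation}

\begin{remark}
This is the energy of \cite{CGO24}, divided by $\eps^2$ and minimized over displacements. Condition (H2) extends the coercivity assumed there to all bonds of the cluster, which is natural once every bond is free to slip. The plastic strains of \cite{CGO24} take all values in $\calB$ if, for each $h\in\calN$, the Burgers vectors of the slip planes not parallel to $h$ generate $\calB$. This is so for the usual fcc and bcc slip systems.
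\end{remark}

\subsection{Defect fields}
A \emph{chain} is a finite sum of oriented arcs with coefficients in $\calB$. We identify it with a measure $b\otimes t\,\calH^1$ and denote its mass by $\M$. For a measure $\nu$ and a length $\ell$ we set
\[
\F_\ell(\nu):=\sup\{\langle\Phi,\nu\rangle: |\Phi|\le1,\ |\nabla\Phi|\le1/\ell\}.
\]
The circulation of $\xi^\pl$ around a face of a lattice cell is assigned to the dual edge through that face. This defines a closed chain $\mu$ on the dual lattice, the \emph{dislocation measure}. We write $\mu_\eps$ for its image under $x\mapsto\eps x$, with unchanged coefficients. Each bond other than $\pm a_i$ forms a loop with a translate of the path in (H1), and we let $\rho$ be the circulation of $\xi^\pl$ along this loop, located at the midpoint of the bond.

A \emph{defect field} is any finitely supported pair $\omega=(\mu,\rho)$ of this type, with values in $\calB$ and with $\mu$ not necessarily closed. We write $|\omega|:=|\mu|+|\rho|$. If $\mu$ is closed, then it bounds a finite chain of dual faces, so $\omega$ comes from a plastic strain. A \emph{lattice segment} is a shortest path in the dual lattice that stays within a bounded distance of the straight segment between its endpoints.

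\subsection{Line tension, stability and renormalized energy}
For a divergence-free $\mu$, let $\beta_\mu$ be the decaying solution of $\curl\beta=\mu$, $\Div\C\beta=0$. If $\mu$ is a straight line with Burgers vector $b$ and direction $t$, then $\beta_\mu$ is $(-1)$-homogeneous. Its energy per unit length between the radii $r$ and $R$ is $\psi(b,t)\log(R/r)$, see \cite{HL68,CGO15}. We extend $\psi$ to be $1$-homogeneous in $t$. It is quadratic in $b$, smooth for $t\ne0$, and comparable to $|b|^2|t|$. For a unit vector $n$ let
\[
\psi_n(b):=\min\{\psi(b,v):v\cdot n=1\}.
\]
We denote by $n(b,t)$ the unit vector in the direction of $\partial_t\psi(b,t)$. Euler's identity gives $t\cdot n(b,t)>0$.

\begin{definition}[Stability]\label{def:stable}
A pair $(b,t)\in(\calB\setminus\{0\})\times S^2$ is stable if, with $n=n(b,t)$:
\begin{itemize}
\item[(S1)] $t/(t\cdot n)$ is the only minimizer of $\psi(b,\cdot)$ on $\{v\cdot n=1\}$, and the Hessian along this plane is positive definite there;
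\item[(S2)] $\psi_n(b)<\sum_{i=1}^k\psi_n(b_i)$ whenever $b=b_1+\dots+b_k$ with $k\ge2$ and $b_i\in\calB\setminus\{0\}$.
\end{itemize}
\end{definition}

These are strict forms of the convexity condition of de Wit and Koehler \cite{dWK59} and of Frank's rule.

\begin{example}
Let $\C$ be isotropic with Poisson ratio $\nu\in[0,\frac12)$. Then $\psi(b,t)=c|b|^2f(\vartheta)$ on $S^2$, where $f=1-\nu\cos^2\vartheta$ and $\vartheta$ is the angle between $b$ and $t$. Both $f+f''=1-2\nu+3\nu\cos^2\vartheta$ and $f+f'\cot\vartheta=1+\nu\cos^2\vartheta$ are positive, so (S1) always holds. If $b$ is a shortest vector of $\calB$, then $\psi_n(b')\ge(1-\nu)\psi_n(b)>\frac12\psi_n(b)$ for all $b'\ne0$, which gives (S2). Thus $(b,t)$ is stable for every $t$. This persists for nearby $\C$.
\end{example}

A \emph{network} $\gamma$ is a finite union of embedded $C^2$ arcs that meet only at their endpoints, with distinct outgoing tangents. Each arc has a constant nonzero Burgers vector in $\calB$, and the associated chain $\mu_\gamma$ is closed. The network is \emph{stable} if $(b,t)$ is stable at every point of every closed arc. We put $\Psi(\gamma):=\int_\gamma\psi(b,t)\,d\calH^1$.

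Fix a real $\varphi\in C_c^\infty((\frac12,2))$ with $\int\varphi^2(s)\frac{ds}s=1$, and let $\theta(r):=\int_r^\infty\varphi^2(s)\frac{ds}s$. The \emph{renormalized energy} is
\begin{equation}\label{eq:W}
W(\gamma):=\lim_{\delta\to0}\Big[\int_{\R^3}\theta(\delta|p|)\,\tfrac12\C\hat\beta_{\mu_\gamma}\cdot\overline{\hat\beta_{\mu_\gamma}}\,\frac{dp}{(2\pi)^3}-\Psi(\gamma)\log\frac1\delta\Big].
\end{equation}
The limit exists by Lemma~\ref{lem:curves} below. The choice of $\varphi$ plays the role of the choice of a core radius.

\section{Decomposition of the energy into scales}\label{sec:scales}

From now on the lattice spacing is $1$. Let $\check\varphi_s$ be the kernel with symbol $\varphi(s|p|)$, and let $\Theta_s(x):=s^{-3}(1+|x|/s)^{-10}$.

\subsection{The energy of a defect field}

\begin{lemma}\label{lem:rep}
There are $s_0\ge1$, a quadratic form $Q$ on defect fields, and convolution operators $f_s$, $s\ge s_0$, with the following properties. We write $Q^{>R}:=\int_R^\infty\|f_s\|_{L^2(\R^3)}^2\frac{ds}s$ and $Q^{<R}:=Q-Q^{>R}$.
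\begin{enumerate}
\item If $\omega$ comes from $\xi^\pl$, then $F_\eps[\xi^\pl]=\eps Q(\omega)$.
\item $Q^{<s_0}(\omega)\ge c_0\|\omega\|_{\ell^2}^2\ge c\,\M(\omega)$, and for every $N$
\begin{equation}\label{eq:kernel}
|Q^{<R}(\omega,\omega')|\le C_N\sum_{1\le2^j\le R}2^{-j}\iint(1+2^{-j}|x-y|)^{-N}\,d|\omega|(x)\,d|\omega'|(y).
\end{equation}
\item One has
\begin{equation}\label{eq:compare}
|f_s(\omega)-k_s*\mu|\le C\,\Theta_s*|\omega|,\qquad\text{where } k_s*\mu:=D_0\,\check\varphi_s*\beta_{\mathsf P\mu}.
\end{equation}
Here $D_0$ is linear with $|D_0A|^2=\frac12\C A\cdot A$, and $\mathsf P$ is a projection onto divergence-free fields such that $\mu-\mathsf P\mu$ is a smooth $(-1)$-homogeneous multiplier applied to $\Div\mu$. In particular $k_s=s^{-2}k_1(\cdot/s)$ with $k_1$ a Schwartz function.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H1) and (H2), each type of loop that enters $\omega$ has a translate in the cluster, and its circulation vanishes on the kernel of $E_\calC$. For small $c_0$ we can therefore write
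\[
E[\xi]=c_0\|\omega\|_{\ell^2}^2+\|D\xi\|_{\ell^2}^2\qquad\text{for }\xi=du-\xi^\pl,
\]
where $D$ is a convolution operator of finite range and $|D\xi(0)|^2\ge\frac12E_\calC[\xi]$. We set $D_0A:=D\xi^A$.

The symbol $T(p)$ of $Dd$ is injective for $p\ne0$ in the Brillouin torus. Indeed, a plane wave in the kernel of $Dd$ is an infinitesimal rigid motion on each cell, hence on all of $\calL$, and being bounded it is constant. Near $p=0$ the matrix $T(p)/|p|$ is smooth in polar coordinates. Its limit $v\mapsto D_0(iv\otimes p/|p|)$ is injective as well. The orthogonal projection $\Pi(p)$ onto $(\operatorname{ran}T(p))^\perp$ is thus smooth away from $0$, and smooth in polar coordinates near $0$.

For $p\ne0$ we recover $\hat\xi^\pl$ from $\hat\omega$, up to a gradient, as $G(p)\hat\omega$. On the bonds $a_i$ we take $\curl^*(-\Delta)^{-1}\mu$, with the difference operators of the basis $a_i$. On the other bonds we sum along the paths in (H1) and correct by $\rho$. With $H:=\Pi\hat DG$ we define, for every defect field,
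\[
Q(\omega):=c_0\|\omega\|_{\ell^2}^2+\int|H\hat\omega|^2\frac{dp}{(2\pi)^3},\qquad \widehat{f_s(\omega)}:=\varphi(s|p|)H\hat\omega .
\]
We take $s_0$ so large that the ball of radius $2/s_0$ lies in the Brillouin zone. Plancherel's theorem gives (i), and the first part of (ii) follows since $\calB$ is discrete.

Near $0$ we have $(G\hat\omega)(h)=\hat\beta^0h+O(1)\hat\omega$, where $\beta^0$ is a $(-1)$-homogeneous multiplier applied to $\mu$ with $\curl\beta^0=\mathsf P\mu$. Here $\mathsf P$ is the Leray projection in lattice coordinates. The limit of $\Pi$ minimizes $|D_0(\hat\beta^0-v\otimes p)|$ over $v$, which produces the equilibrium field. Hence $H\hat\omega=D_0\hat\beta_{\mathsf P\mu}+H_1\hat\omega$, with $H_1$ bounded and smooth in polar coordinates. Inverting the Fourier transform on dyadic shells gives \eqref{eq:kernel} and \eqref{eq:compare}.
\end{proof}

We also need a local energy of finite range. The kernel $K_s$ of $f_s$ satisfies $|K_s(x)|\le C_Ns^{-2}(1+|x|/s)^{-N}$ for all $N$. Hence there is a nondecreasing function $r(s)=s^{1+o(1)}\ge s$ with $|K_s(x)|\le Cs^{-10}(1+|x|)^{-10}$ for $|x|\ge r(s)$. Let $g_s(\omega)$ be obtained from $f_s(\omega)$ by restricting the kernel to $|x|\le r(s)$. Then $\|f_s-g_s\|_{L^2}\le Cs^{-10}\|\omega\|_{\ell^2}$ and $\|f_s\|_{L^2}\le Cs\|\omega\|_{\ell^2}$. For a large $s_1$ and a small $c_1>0$, the measure
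\[
\calE_R=\calE_R(\omega;\cdot):=c_1|\omega|+\Big(\int_{s_1}^R|g_s(\omega)|^2\frac{ds}s\Big)dx
\]
therefore satisfies $\calE_R(\R^3)\le Q^{<R}(\omega)$. It increases with $R$. By \eqref{eq:compare}, for every set $U$ that contains the ball $B_{2r(s)}(x)$,
\begin{equation}\label{eq:local}
|g_s(\omega)-k_s*(1_U\mu)|(x)\le C\,\Theta_s*(1_U|\omega|)(x).
\end{equation}

\subsection{The energy of curves}
For a straight line $\mu$, the integral of $|k_s*\mu|^2$ over a cross section does not depend on $s$, by scaling. Integrating in $ds/s$ and using Plancherel's theorem shows that it equals $\psi(b,t)$.

\begin{lemma}\label{lem:curves}
(i) Let $\pi:[z_0,z_1]\to\R^3$ satisfy $\pi(z)\cdot n=z$ and $|\pi'|\le\Lambda$. Let $v$ be the mean of $\pi'$, and $\mu_\pi$ the chain with coefficient $b$ along $\pi$. Then, with $C=C(b,\Lambda)$,
\[
\|k_s*\mu_\pi\|_{L^2}^2\ge(z_1-z_0)\psi(b,v)-C\int_{z_0}^{z_1}|\pi'-v|^2dz-Cs .
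\]
(ii) If $\gamma$ is a network or an embedded $C^2$ arc, then $|k_s*\mu_\gamma|\le C/s$, and $\|k_s*\mu_\gamma\|_{L^2}^2=\Psi(\gamma)+O(s)$ for $s\le1$. For a network and $R\le L$,
\begin{equation}\label{eq:top}
\int_R^\infty\|k_s*\mu_{L\gamma}\|_{L^2}^2\frac{ds}s=L\Big(\Psi(\gamma)\log\frac LR+W(\gamma)+O(R/L)\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\|k_s*\mu_\pi\|^2=\iint G_s(\pi(z)-\pi(z'))[\pi'(z),\pi'(z')]\,dz\,dz'$, where $G_s=s^{-1}G_1(\cdot/s)$ and $G_1$ is a Schwartz function. The identity for straight lines reads $\int_\R G_s(hv)[v,v]\,dh=\psi(b,v)$.

(i) Extend $\pi$ to $\R$ with velocity $v$. With $h=z-z'$, the argument of $G_s$ is $hV$, where $V$ is the mean of $\pi'$ between $z'$ and $z$. We expand $G_s(hV)[A,A']$ around $V=A=A'=v$. Since $V\cdot n=1$, the function and its first two derivatives in $(V,A,A')$ are bounded by $Cs^{-1}(1+|h|/s)^{-3}$. For fixed $h$ the linear terms have integral zero over $z\in\R$, because $\int(\pi'-v)=0$. By Jensen's inequality the quadratic terms contribute at most $C\int|\pi'-v|^2$. The integrand differs from $G_s(hv)[v,v]$ only if the interval between $z'$ and $z$ meets $[z_0,z_1]$. Restricting the difference to $[z_0,z_1]^2$ therefore costs $O(s)$.

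(ii) The pointwise bound holds since $\gamma$ has length at most $C\varrho$ in any ball of radius $\varrho$. On an arc parametrized by arclength, the integrand differs from $G_s(h\,t(z))[t(z),t(z)]$ by at most $C(1+|h|/s)^{-3}$. The ends contribute $O(s)$, and so do pairs of distinct arcs, since their outgoing tangents differ. For $s\ge1$ we have $\|k_s*\mu_\gamma\|^2\le C/s$. The integral in \eqref{eq:W} equals $\int_\delta^\infty\|k_s*\mu_\gamma\|^2\frac{ds}s$. Hence $W$ exists, and \eqref{eq:top} follows by scaling.
\end{proof}

\section{Lower bound across a slab}\label{sec:slab}

Given a unit vector $n$, we call $x\cdot n$ the height of $x$ and identify an interval $I$ with the slab $\{x\cdot n\in I\}$. A defect field \emph{carries $b$ across $I$} if $\mu$ has no boundary in the open slab and the slices $\mu_z$ at generic heights $z\in I$ have total multiplicity $b$.

\begin{theorem}\label{thm:slab}
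Let $(b,t_0)$ be stable. There are a constant $C$ and a neighbourhood of $t_0$ in $S^2$ such that the following holds for all $t$ in it, with $n=n(b,t)$. If $R\ge s_1$, $|I|\ge R^2$, and $\omega$ carries $b$ across $I$, then
\[
Q^{<R}(\omega)\ge\calE_R(I)\ge\frac{|I|}{t\cdot n}\big(\psi(b,t)\log R-C\big).
\]
\end{theorem}

\subsection{Coarse graining with a concave weight}
We use orthonormal coordinates with third axis $n$. For $j\in\Z$ let $\calG_j$ be the set of faces of the cubic grid $y+2^j\Z^3$. The shift $y$ is uniformly distributed in a dyadic cube larger than all scales considered, and $\Ex$ denotes the mean over $y$. For a polyhedral chain $P$ let $P(F)\in\calB$ be its flux through $F$, and set
\[
n_j(P):=2^j\sum_{F\in\calG_j}|P(F)|^{3/4}.
\]
Counting crossings gives
\begin{equation}\label{eq:crofton}
\Ex\,n_j(P)\le C\,\Ex\,2^j\sum_{F\in\calG_j}|P(F)|\le C\,\M(P).
\end{equation}
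Let $P^j$ be the chain with coefficient $P(F)$ on the segment between the centers of the two cubes adjacent to $F\in\calG_j$. Then $P^j\to P$ weakly as $j\to-\infty$. The chain $P^{j+1}$ arises from $P^j$ by moving each center to the center of its parent cube. At distance more than $C2^j$ from $\partial P$ we thus have
\begin{equation}\label{eq:deform}
P^{j+1}-P^j=\partial S_j,\qquad S_j=\sum_{F\in\calG_j}P(F)\Sigma_F,
\end{equation}
where $\Sigma_F$ is a surface of area at most $C4^j$ within distance $C2^j$ of $F$.

\begin{lemma}\label{lem:coarse}
Let $R$ be large, let $\mu$ have no boundary in the slab $I$, and let $\calE_R(I)\le R^{1.1}$. Then there is $j$ with $R^{0.6}\le2^j\le R^{0.7}$ such that
\[
\Ex\,2^j\sum_F|\mu(F)|^{3/4}\le C\,\frac{\calE_R(I)}{\log R},
\]
where $F$ runs over the faces in $\calG_j$ at distance at least $R^{0.95}$ from the complement of the slab.
\end{lemma}

\begin{proof}
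Let $I_q$ be the set of points at distance at least $qR^{0.95}$ from the complement of the slab, and let $\mu':=1_I\mu$. Note that $|\omega|(I)\le C\calE_R(I)\le CR^{1.1}$.

\emph{Step 1: A local strain.} We set
\[
\beta:=\int_{R^{0.5}}^{R^{0.9}}\check\varphi_s*\check\varphi_s*\beta_{\mathsf P\mu'}\frac{ds}s,\qquad e:=\tfrac12(\beta+\beta^T),
\]
so that $D_0\beta=\int\check\varphi_s*(k_s*\mu')\frac{ds}s$. The map $(h_s)\mapsto\int\check\varphi_s*h_s\frac{ds}s$ is a contraction from $L^2(dx\,ds/s)$ to $L^2$. By rapid decay, the values of $k_s*\mu'$ outside $I_{1/8}$ contribute at most $CR^{-10}|\omega|(I)$ to the norm of $D_0\beta$ in $L^2(I_{1/4})$. On $I_{1/8}$ we use \eqref{eq:local}, whose right-hand side has squared $L^2$ norm at most $Cs^{-3}|\omega|(I)^2$. This gives
\begin{equation}\label{eq:e}
\|e\|_{L^2(I_{1/4})}^2\le C\calE_R(I).
\end{equation}
Let $m$ be an integer to be fixed below, let $2^j\in[R^{0.6},R^{0.7}]$, and put $i:=j-m$. Let $\chi_i$ be a standard mollifier of radius $2^i$. We claim that
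\begin{equation}\label{eq:curl}
\curl(\beta*\chi_i)=\mu*\chi_i+O(R^{-1.6})\qquad\text{on }I_{1/2}.
\end{equation}
Indeed, $\curl\beta$ is the multiplier $\theta(R^{0.5}|p|)-\theta(R^{0.9}|p|)$ applied to $\mathsf P\mu'$. Since $\Div\mu'$ is supported on the boundary of the slab, dropping $\mathsf P$ produces an error smaller than any power of $R$. The first term of the multiplier acts on $\chi_i$ as the identity, up to an error of the same kind. The second contributes at most $CR^{-2.7}\M(\mu')$.

\emph{Step 2: The flux through a face.} For a smooth matrix field $\tilde\beta$ with symmetric part $\tilde e$ and skew part $A$, the derivative $\nabla A$ is a fixed linear combination of $\nabla\tilde e$ and $\curl\tilde\beta$. If $F\in\calG_j$ has center $x_F$, then
\[
\oint_{\partial F}\tilde\beta\tau=\oint_{\partial F}\tilde e\tau-\oint_{\partial F}(\partial_\tau A)(x-x_F).
\]
We apply this to $\tilde\beta=\beta*\chi_i$. For $F\subset I_{1/2}$, Stokes' theorem and \eqref{eq:curl} give
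\begin{equation}\label{eq:cesaro}
\Big|\int_F(\mu*\chi_i)\nu_F\Big|\le|\langle\Phi_F,e\rangle|+C2^j\int_{\partial F}|\mu*\chi_i|+CR^{-0.2}.
\end{equation}
Here $\Phi_F=4^{-j}\Phi(2^{-j}(\cdot-x_F))$, where $\Phi\in C_c^\infty$ has mean zero and depends only on $m$ and on the normal $\nu_F$. By Plancherel's theorem and \eqref{eq:e},
\begin{equation}\label{eq:bessel}
\sum_j\Ex\,2^j\sum_{F\in\calG_j,\,F\subset I_{1/2}}|\langle\Phi_F,e\rangle|^2\le C_m\calE_R(I).
\end{equation}

For $h\le i$ let $\sigma_h$ be the sum of $|\mu(F')|$ over the faces $F'\in\calG_h$ within distance $C2^i$ of $\partial F$. Near $F$ we have $\mu=\mu^i-\sum_{h<i}\partial S_h$. The flux of $\mu^i*\chi_i$ through $F$ is a mean of fluxes of $\mu^i$ through translates of $F$, so it differs from $\mu(F)$ by at most $C\sigma_i$. By Stokes' theorem the flux of $\partial S_h*\chi_i$ is at most $C4^{h-i}\sigma_h$. Moreover,
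\[
\int_{\partial F}|\mu^i*\chi_i|\le C2^{-i}\sigma_i,\qquad\int_{\partial F}|\partial S_h*\chi_i|\le C2^{-i}4^{h-i}\sigma_h .
\]
Thus \eqref{eq:cesaro} becomes
\[
|\mu(F)|\le|\langle\Phi_F,e\rangle|+C\Err(F)+CR^{-0.2},\qquad\Err(F):=2^m\sum_{h\le i}4^{h-i}\sigma_h .
\]
Since $\mu(F)$ is either zero or bounded away from zero, we conclude that
\begin{equation}\label{eq:face}
|\mu(F)|^{3/4}\le C|\langle\Phi_F,e\rangle|^2+C\Err(F)^{3/4},
\end{equation}
with $C$ independent of $m$.

\emph{Step 3: Summation over the scales.} Let $N_h$ be the mean of $2^h\sum|\mu(F)|^{3/4}$, taken over the faces in $\calG_h$ at distance at least $\frac12R^{0.95}+C_12^h$ from the complement of the slab. If $C_1$ is large and $F$ is counted in $N_j$, then the faces in $\sigma_h$ are counted in $N_h$. Given $\calG_i$, the grid $\calG_j$ is uniformly distributed among $8^m$ possibilities. A given $F'$ is therefore within $C2^i$ of an edge of $\calG_j$ with probability at most $C4^{-m}$. By subadditivity of the power $3/4$,
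\[
\Ex\,2^j\sum_F\Err(F)^{3/4}\le C\,2^j2^{3m/4}4^{-m}\sum_{h\le i}4^{3(h-i)/4}2^{-h}N_h=C2^{-m/4}\sum_{h\le i}2^{(h-i)/2}N_h .
\]
We sum \eqref{eq:face} over all $j$ with $2^j\in[R^{0.6},R^{0.7}]$, and use $N_h\le C|\omega|(I)$ for the levels below this range. With \eqref{eq:bessel} we obtain
\[
\sum_jN_j\le C_m\calE_R(I)+C2^{-m/4}\sum_jN_j .
\]
We fix $m$ so that the last term can be absorbed. There are at least $c\log R$ values of $j$, and the lemma follows.
\end{proof}

Let $\omega$ carry $b\ne0$ across $I$. On each horizontal plane of the grid, $\sum_F|\mu(F)|^{3/4}\ge|b|^{3/4}$. We divide $I$ into intervals of length between $R$ and $2R$, and apply the lemma to those with energy at most $R^{1.1}$. For large $R$ and $|I|\ge R$ this yields
\begin{equation}\label{eq:crude}
\calE_R(I)\ge c\min\{|b|^{3/4},R^{0.05}\}\,|I|\log R .
\end{equation}

We call a generic height $z$ \emph{$d$-simple} if there are a point $x_z$ and a polyhedral chain $c_z$, both at height $z$, with $\partial c_z=\mu_z-b\delta_{x_z}$ and $\M(c_z)\le d$. For an interval $B=[z,z']$ with simple endpoints we define
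\[
v_B:=\frac{x_{z'}-x_z}{|B|},\qquad Z_B:=1_B\mu+c_z-c_{z'}-b\,[x_z,x_{z'}].
\]
The chain $Z_B$ is closed.

\begin{lemma}\label{lem:block}
Let $R$ be large and $R\le|B|\le R^{1.05}$. Suppose that the endpoints of $B$ are $R$-simple, and that $\calE_R(I')\le\Lambda|I'|\log R$ for each subinterval $I'$ containing one of them. Then $|v_B|\le C$, and $Z_B=\partial S_B$ with $S_B$ supported in the slab $B$ and $\M(S_B)\le C|B|^2$. The constant depends only on the model, $b$ and $\Lambda$.
\end{lemma}

\begin{proof}
The chain $P:=1_B\mu+c_z-c_{z'}$ has mass at most $CR$ within distance $2R^{0.95}$ of the end planes. By Lemma~\ref{lem:coarse} and \eqref{eq:crofton}, $\Ex\,n_j(P)\le C|B|$ for some $j$ with $2^j\le R^{0.7}$. The support of $P^j$ connects the cubes of $x_z$ and $x_{z'}$, whence $|v_B|\le C$. Therefore $\Ex\,n_j(Z_B)\le C|B|$ and $\M(Z_B)\le C|B|\log R$.

We apply \eqref{eq:deform} to $Z_B$, choosing $\calG_j$ so that $n_j(Z_B)\le C|B|$ and $\sum_{h<j}\M(S_h)\le C2^j\M(Z_B)\le|B|^2$. By subadditivity, the mean of $n_{h+1}$ over the eight possible grids $\calG_{h+1}$ is at most $n_h$. We can thus choose the coarser grids successively so that $n_h(Z_B)\le C|B|$ for all $h\ge j$. Then $Z_B^h=0$ once $2^h>C|B|$, and
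\[
\sum_{h\ge j}\M(S_h)\le C\sum_{2^h\le C|B|}4^h(2^{-h}|B|)^{4/3}\le C|B|^2 .
\]
We take for $S_B$ the nearest-point projection of $-\sum_hS_h$ onto the slab.
\end{proof}

\subsection{Splitting into strands}
We fix a set $U$ of unit vectors. For $b\in\calB\setminus\{0\}$ let $\alpha(b)$ be the supremum of the numbers $a$ with the following property: for each $\delta>0$ and all sufficiently large $R$,
\[
\calE_R(I)\ge a|I|\log R\quad\text{whenever $n\in U$, $|I|\ge R^{1+\delta}$ and $\omega$ carries $b$ across $I$.}
\]
By \eqref{eq:crude}, $\alpha(b)\ge c|b|^{3/4}$. We set
\[
\alpha^*(b):=\min\{\alpha(b_1)+\alpha(b_2):b_1+b_2=b,\ b_1,b_2\in\calB\setminus\{0\}\}.
\]

\begin{lemma}\label{lem:split}
Let $a<\alpha^*(b)$ and $\delta\in(0,1)$. Let $R$ be large, $n\in U$, and let $\omega$ carry $b$ across an interval $I$ of length $R^{1+\delta}$. If $\calE_R(I)\le a|I|\log R$, then at least half of the heights in $I$ are $R^{1+2\delta}$-simple.
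\end{lemma}

\begin{proof}
We have $|\omega|(I)\le C|I|\log R$. Call a vertical coordinate plane \emph{light} if, for every $\varrho>0$, the mass of $1_I|\omega|$ within distance $\varrho$ of it is at most $c_*\varrho$. We take $c_*$ so small that no edge of $\mu$ contained in the slab meets a light plane. By the maximal inequality, in each of the two horizontal directions the positions of the planes that are not light have measure at most $\Delta:=C|I|\log R$. Light planes therefore cut the slab into columns of width at most $6\Delta$. Let $I'$ be $I$ shortened by $3r(R)$ at both ends. Each column carries a well-defined Burgers vector across $I'$.

Suppose that some column carries $b_1\notin\{0,b\}$. Let $\omega_1$ consist of the defects of the slab in this column, and $\omega_2$ of the remaining ones. On $I'$ we have $|g_s(\omega)|^2=|g_s(\omega_1)|^2+|g_s(\omega_2)|^2$, except within distance $r(s)$ of four light planes. The fields there are generated by a mass of at most $Cr(s)$, and $\|K_s\|_{L^2}^2\le C/s$. Hence
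\[
\calE_R(\omega;I)\ge\calE_R(\omega_1;I')+\calE_R(\omega_2;I')-C\int_{s_1}^R\frac{r(s)^2}{s}\frac{ds}s ,
\]
and the last term is $o(|I|)$. Large values of $|b_1|$ are excluded by \eqref{eq:crude}. For the finitely many others, the definition of $\alpha$ contradicts $a<\alpha^*(b)$ when $R$ is large.

Thus one column carries $b$ and all others carry $0$. For at least half of the heights in $I$, the slice $\mu_z$ has total variation at most $C\log R$ and $z\in I'$. Joining each of its points to the center of its column gives $c_z$, with mass at most $C\Delta\log R\le R^{1+2\delta}$.
\end{proof}

\subsection{Following a single strand}

\begin{proposition}\label{prop:tree}
Let $0<a<\alpha^*(b)$ and $c_2>0$. Suppose that for each $n\in U$ there are $a_n\in[0,a]$ and $v_n$ with $|v_n|\le1/c_2$ such that
\begin{equation}\label{eq:convex}
\psi(b,v)\ge a_n+c_2\min\{1,|v-v_n|^2\}\qquad\text{whenever }v\cdot n=1 .
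\end{equation}
Then for each $\delta>0$ there is $C$ such that $\calE_R(I)\ge|I|(a_n\log R-C)$ whenever $n\in U$, $R\ge s_1$, $|I|\ge R^{1+\delta}$ and $\omega$ carries $b$ across $I$.
\end{proposition}

\begin{proof}
We choose $\kappa,\tau>0$ and then $\Lambda,K$ such that
\[
a+3\kappa<\alpha^*(b),\qquad(1-2\tau)(a+3\kappa)\ge a+2\kappa,\qquad\frac{2(a+\kappa)}\Lambda+\frac2K<\vartheta:=\frac{\kappa}{3(a+2\kappa)} .
\]
A small $\eta\le\min\{\tau,\delta/2,0.01\}$ is fixed in Step~3, and $R_*$ is large depending on all of these. The constants $C$ in Steps 1 and 2 do not depend on $\eta$. We may assume $R\ge R_*^2$. Let
\[
R_j:=R^{(1-\eta)^j},\qquad\ell_j:=R_j^{1+\eta},\qquad w_j:=\log\frac{R_j}{R_{j+1}}=\eta\log R_j,\qquad\calE^j:=\calE_{R_j},
\]
and let $J$ be the last index with $R_J\ge R_*$.

\emph{Step 1: The blocks.} We divide $I$ into blocks of generation $0$, and for $1\le j\le J$ each active block of generation $j-1$ into blocks of generation $j$, as follows. Let $B$ be the interval to be divided. Let $Y$ be the set of $R_j^{1-\tau}$-simple heights $z\in B$ such that
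\begin{equation}\label{eq:max}
\calE^j(I')\le\Lambda|I'|\log R_j\qquad\text{for all intervals $I'$ with }z\in I'\subseteq B .
\end{equation}
We cut $B$ at a maximal $\ell_j$-separated subset of $Y\cup\partial B$ that contains $\partial B$. For each new cut we fix $x_z$ and $c_z$ once and for all. A resulting block $B'$ is called
\begin{itemize}
\item \emph{high} if $\calE^j(B')>(a+\kappa)|B'|\log R_j$;
\item \emph{discarded} if it is not high and contains an endpoint of $B$;
\item \emph{active} otherwise.
\end{itemize}

We claim that a block which is not high has length less than $K\ell_j$. Suppose otherwise. Put $R':=R_j^{1-2\tau}$ and fill $B'$ with intervals of length $(R')^{1+\tau/2}$. Those on which the mean of $\calE_{R'}$ exceeds $(a+3\kappa)\log R'$ cover a fraction at most $(a+\kappa)/(a+2\kappa)$ of $B'$. Lemma~\ref{lem:split} applies to the others, so the $R_j^{1-\tau}$-simple heights cover a fraction at least $\vartheta$. An interval that violates the inequality in \eqref{eq:max} contains no point of $Y$. If it meets the interior of $B'$, it is thus contained in $B'$. By the covering lemma on the line, such intervals cover a fraction at most $2(a+\kappa)/\Lambda$. Hence $Y\cap B'$ has a point at distance more than $\ell_j$ from both ends of $B'$, contradicting maximality.

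Consider a block of generation $j$ which is active or has an active parent. Its endpoints are cuts of generation $j$ or $j-1$, so they are $R_j$-simple because $\eta\le\tau$. Its length lies between $\ell_j$ and $R_j^{1.05}$. By \eqref{eq:max}, Lemma~\ref{lem:block} applies to it with $R_j$ and $2\Lambda$.

\emph{Step 2: The energy on one scale.} Let $B$ be active of generation $j\le J-3$, and let $s\in[R_{j+1},R_j]$. The block $B$ is partitioned into its active descendants of generation $j+3$ and its high or discarded descendants of generations $j+1$, $j+2$, $j+3$. We call the latter \emph{terminal} and denote their total length by $h_B$. The active members have length at most $K\ell_{j+3}\le KR_{j+1}^{1-\eta}$. We show that, with $B'$ running over the partition,
\begin{equation}\label{eq:window}
\int_B|g_s|^2dx\ge|B|\psi(b,v_B)-C\sum_{B'}|B'|\,|v_{B'}-v_B|^2-Ch_B-|B|R_j^{-\eta/2}.
\end{equation}

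Let $B=[z_0,z_1]$, and let $\pi$ be the polygon through the points $x_z$ of the partition. By Lemma~\ref{lem:block}, $|\pi'|\le C$ and
\[
1_B\mu=\mu_\pi+\sum_{B'}\partial S_{B'}-c_{z_0}+c_{z_1}.
\]
Let $X$ be the set of heights in $B$ that lie within $2r(R_j)$ of $\partial B$, or within $|B'|$ of a terminal $B'$ with $|B'|\ge s$. Then $|X|\le4r(R_j)+3h_B$. We have $\|k_s\|_{L^1}\le Cs$ and $\int_{|x|>\varrho}|\nabla k_s|\le C\min\{1,s/\varrho\}$. With \eqref{eq:local} this gives
\[
\int_{B\setminus X}|g_s-k_s*\mu_\pi|\,dx\le C|\omega|(B)+CsR_j+C\sum_{B'}|B'|^2\min\Big\{1,\frac s{|B'|}\Big\}.
\]
We multiply by $\|k_s*\mu_\pi\|_{L^\infty}\le C/s$. The terminal blocks then contribute at most $Ch_B$. All other terms contribute at most $C|B|R_{j+1}^{-\eta}$, since $|\omega|(B)\le C|B|\log R_j$.

The integral of $|k_s*\mu_\pi|^2$ over the plane at height $z$ is at most $C(1+\operatorname{dist}(z,B)/s)^{-2}$. Hence
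\[
\int_{B\setminus X}|k_s*\mu_\pi|^2dx\ge\|k_s*\mu_\pi\|_{L^2}^2-C|X|-Cs .
\]
We combine these estimates by means of $|g|^2\ge|f|^2-2|f||g-f|$ and apply Lemma~\ref{lem:curves}(i). Since $r(R_j)\le|B|R_j^{-\eta+o(1)}$, this proves \eqref{eq:window} for large $R_*$.

\emph{Step 3: Summation.} Let $\mathcal A_j$ be the union of the active blocks of generation $j$. Let $H_j$ and $V_j$ be the total lengths of the high and of the discarded blocks of that generation. Each divided interval has at most two discarded blocks, so $V_j\le2K|I|R_j^{-\eta}$. We set
\[
D_j:=\calE^j(\mathcal A_j)-a_n|\mathcal A_j|\log R_j,\qquad T_j:=\sum_{B\text{ active of generation }j}|B|\,|v_B-v_n|^2\le C|I| .
\]
Since $v_B$ is the mean of the $v_{B'}$,
\[
\sum_{B'}|B'|\,|v_{B'}-v_B|^2=\sum_{B'}|B'|\,|v_{B'}-v_n|^2-|B|\,|v_B-v_n|^2 .
\]
We insert this and \eqref{eq:convex} into \eqref{eq:window}, sum over $B$, and integrate in $ds/s$. For the scales below $R_{j+1}$ we use $\calE^{j+1}(\mathcal A_j)\ge\calE^{j+1}(\mathcal A_{j+1})+(a_n+\kappa)H_{j+1}\log R_{j+1}$. The result is
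\begin{align*}
D_j\ge D_{j+1}&+(\kappa H_{j+1}-aV_{j+1})\log R_{j+1}\\
&+w_j\Big[(c_3+C_2)T_j-C_2T_{j+3}-C_3\sum_{i=j+1}^{j+3}(H_i+V_i)-|I|R_j^{-\eta/2}\Big],
\end{align*}
with $c_3,C_2,C_3>0$ independent of $\eta$. We now fix $\eta$ so small that
\[
C_2(1-\eta)^{-3}\le c_3+C_2,\qquad3C_3\,\eta(1-\eta)^{-3}\le\kappa ,
\]
and sum over $0\le j\le J-3$. Every $T_i$ and $H_i$ then has a nonnegative coefficient, except in the last three generations. There $\log R_i\le2\log R_*$, so these terms, as well as $D_{J-2}$, are at least $-C|I|$. The remaining errors are bounded by $C|I|\sum_jR_j^{-\eta/2}\log R_j\le C|I|$. Thus $D_0\ge-C|I|$, and
\[
\calE_R(I)-a_n|I|\log R\ge D_0-aV_0\log R\ge-C|I| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
Let $U$ be a neighbourhood of $n(b,t_0)$ and let $\psi_U:=\inf_{n\in U}\psi_n$. For any $b'\ne0$ and any positive $a<\min\{\psi_U(b'),\alpha^*(b')\}$, Proposition~\ref{prop:tree} applies with $a_n=a$ and $v_n=n$. Hence
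\[
\alpha(b')\ge\min\{\psi_U(b'),\alpha^*(b')\}.
\]
Let $\bar\psi(b')$ be the minimum of $\sum_i\psi_U(b_i)$ over all decompositions $b'=\sum_ib_i$, including the trivial one. We claim that $\alpha\ge\bar\psi$. The sublevel sets of $\alpha$ are finite, so otherwise there is a counterexample $b'$ with least $\alpha(b')$. It satisfies $\alpha(b')<\psi_U(b')$, hence $\alpha(b')\ge\alpha(b_1)+\alpha(b_2)$ for some splitting $b'=b_1+b_2$. Neither $b_i$ is a counterexample, so $\alpha(b')\ge\bar\psi(b_1)+\bar\psi(b_2)\ge\bar\psi(b')$, a contradiction.

By (S2) and continuity it follows that $\alpha^*(b)>\sup_{n\in U}\psi_n(b)$ if $U$ is small. By (S1), after shrinking $U$, condition \eqref{eq:convex} holds with $a_n=\psi_n(b)$ and $v_n$ the minimizer. For $t$ near $t_0$ and $n=n(b,t)$, the vector $t/(t\cdot n)$ is a critical point near this nondegenerate minimizer, so it equals $v_n$. Thus $\psi_n(b)=\psi(b,t)/(t\cdot n)$, and Proposition~\ref{prop:tree} with $\delta=1$ concludes the proof.
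\end{proof}

\section{The asymptotic expansion}\label{sec:main}

We first define the cell problem. For large $\ell$ let $R_\ell:=\ell(\log\ell)^{-20}$ and $d_\ell:=\ell(\log\ell)^{-40}$.

\begin{definition}
An $\ell$-piece for $(b,t)$ is a defect field $\omega$ supported in the ball $B_{\ell/2+d_\ell}(0)$, with $\partial\mu=b(\delta_y-\delta_x)$ and
\[
|x+\tfrac\ell2t|<d_\ell,\qquad|y-\tfrac\ell2t|<d_\ell,\qquad\F_\ell\big(\mu-b\,[-\tfrac\ell2t,\tfrac\ell2t]\big)<d_\ell .
\]
We set $\val(\omega,t):=\ell^{-1}Q^{<R_\ell}(\omega)-\psi(b,t)\log R_\ell$, and denote by $m_\ell(b,t)$ its infimum over all $\ell$-pieces for $(b,t)$.
\end{definition}

The conditions are open in $t$, so $m_\ell(b,\cdot)$ is upper semicontinuous.

\begin{theorem}\label{thm:main}
Assume (H1) and (H2).
\begin{enumerate}
\item (Core energy) For each stable pair $(b,t)$ the limit $\core(b,t):=\lim_{\ell\to\infty}m_\ell(b,t)$ exists and is finite. It is locally bounded and upper semicontinuous on the set of stable pairs.
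\item (Expansion) Let $\gamma$ be a stable network, and let $\delta_\eps/\eps\to\infty$ and $\delta_\eps\le|\log\eps|^{-200}$. Then, as $\eps\to0$,
\begin{multline*}
\inf\{F_\eps[\xi^\pl]:\F_1(\mu_\eps-\mu_\gamma)\le\delta_\eps\}\\
=\Psi(\gamma)\log\frac1\eps+W(\gamma)+\int_\gamma\core(b,t)\,d\calH^1+o(1).
\end{multline*}
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Proposition~\ref{prop:core}. With $L=1/\eps$ we have $F_\eps=Q(\omega)/L$ and $\F_1(\mu_\eps-\mu_\gamma)=\F_L(\mu-\mu_{L\gamma})/L$. Part (ii) thus follows from Propositions~\ref{prop:lower} and~\ref{prop:upper}.
\end{proof}

\begin{remark}
The quantities $\Psi$ and $W$ depend on the lattice energy only through $\C$, but $\core$ does not. Adding $\sigma\|\omega\|_{\ell^2}^2$ to $E$ gives another admissible cluster energy with the same $\C$, and raises $\core$ by at least $c\sigma$.
\end{remark}

\subsection{The core energy}
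A lattice segment is a piece. It differs from the straight segment by $O(\ell)$ closed chains of bounded size and by two short segments. By \eqref{eq:compare}, its field $f_s$ differs from that of the straight segment by at most $C(\ell+s)$ in $L^1$, and both fields are bounded by $C/s$. Hence $\|f_s\|^2\le\ell\psi(b,t)+C\ell/s+Cs$ for $s\le\ell$, and
\begin{equation}\label{eq:above}
m_\ell(b,t)\le C .
\end{equation}
It therefore suffices to consider pieces with $Q^{<R_\ell}\le C\ell\log\ell$. These have mass at most $C\ell\log\ell$.

\begin{lemma}[Concatenation]\label{lem:chain}
Let $\Gamma$ be a segment or a subarc of a given network. Let $\omega_0$ be an $\ell$-piece for $(b,t)$ for every tangent $t$ of $\Gamma$, with $Q^{<R_\ell}(\omega_0)\le C\ell\log\ell$. For large $L$ there is a defect field $\omega$ with $\partial\mu=b(\delta_y-\delta_x)$, where $x,y$ are the dual lattice points nearest to the ends of $L\Gamma$, such that:
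\begin{enumerate}
\item $\omega$ is supported within distance $C'$ of $L\Gamma$, and has mass at most $C'\varrho$ in each ball of radius $\varrho\ge1$;
\item apart from the segments joining $x,y$ to the ends of $L\Gamma$, the chain $\mu-\mu_{L\Gamma}$ is a sum of at most $C'L$ closed chains of mass and diameter at most $C'$;
\item for $R_\ell\le R\le L$,
\[
Q^{<R}(\omega)\le L\int_\Gamma\big(\psi(b,t)\log R+\val(\omega_0,t)+C(\log\ell)^{-4}\big)\,d\calH^1+C'R .
\]
\end{enumerate}
Neither $C$ nor $C'$ depends on $L$ or $R$, and $C$ does not depend on $\ell$ or on the subarc.
\end{lemma}

\begin{proof}
Let $\lambda:=\log\ell$ and $L':=L\calH^1(\Gamma)$. We mark points on $L\Gamma$ at arclength distance $\ell(1+\lambda^{-10})$, the first and the last at distance between $\ell$ and $3\ell$ from the ends. We center a lattice translate of $\omega_0$ within $O(1)$ of each point. We join the translates to each other, and to $x$ and $y$, by lattice segments. This gives (i).

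The translates are at mutual distance at least $\frac12R_\ell\lambda^{10}$. By \eqref{eq:kernel} their interactions in $Q^{<R_\ell}$ add up to at most $CL'\lambda^{-4}$. The lattice segments have total length at most $CL'\lambda^{-10}$, and by \eqref{eq:kernel} their energy is at most $CL'\lambda^{-9}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:lowchain}
Q^{<R_\ell}(\omega)\le\frac{L'}\ell Q^{<R_\ell}(\omega_0)+CL'\lambda^{-4}.
\end{equation}

We connect the endpoints of the translates to $L\Gamma$ by segments of length at most $Cd_\ell$. This yields the decomposition in (ii), with closed chains $Z_i$ contained in balls $B_i$ of radius $C\ell$ along the curve, and with $\F_\ell(Z_i)\le Cd_\ell$. Closed chains have mean zero, so $|\langle\Phi,Z_i\rangle|\le C\ell d_\ell\sup_{B_i}|\nabla\Phi|$. For $s\ge R_\ell=(\ell d_\ell)^{1/2}$, this and \eqref{eq:compare} show that $h_s:=f_s(\omega)-k_s*\mu_{L\Gamma}$ satisfies
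\[
\|h_s\|_{L^1}\le CL'd_\ell+Cs,\qquad\|h_s\|_{L^\infty}\le C\frac{\ell d_\ell}{s^3}\Big(1+\frac s\ell\Big)\le\frac Cs .
\]
By Lemma~\ref{lem:curves}(ii), $\|f_s(\omega)\|^2\le L\Psi(\Gamma)+CL'd_\ell/s+C's$ for $R_\ell\le s\le L$. We integrate from $R_\ell$ to $R$ and add \eqref{eq:lowchain} to obtain (iii).
\end{proof}

\begin{proposition}\label{prop:core}
On each compact set of stable pairs, $|m_\ell|\le C$ for all large $\ell$, and $m_\ell$ converges pointwise to an upper semicontinuous function.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:chain} with $\Gamma=[-t/2,t/2]$. For $n=n(b,t)$, the field $\omega$ carries $b$ across a slab of thickness $L\,t\cdot n-O(1)$. We compare (iii) for $R=R_\ell$ with Theorem~\ref{thm:slab} and let $L\to\infty$. This gives $\val(\omega_0,t)\ge-C$, and with \eqref{eq:above} the bound follows.

By (i) and (ii), $\omega$ is an $L$-piece for large $L$. Hence (iii) for $R=R_L$ gives
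\[
\limsup_{L\to\infty}m_L(b,t)\le m_\ell(b,t)+C(\log\ell)^{-4}.
\]
The limit therefore exists and is the infimum of the right-hand side over large $\ell$. As an infimum of upper semicontinuous functions, it is upper semicontinuous.
\end{proof}

We write $\underline m_\ell:=\inf_{\ell'\ge\ell}m_{\ell'}$. These functions are locally uniformly bounded and increase to $\core$.

\subsection{Lower bound}

\begin{proposition}\label{prop:lower}
Let $\gamma$ be a stable network. If $\mu$ is closed and $\F_L(\mu-\mu_{L\gamma})\le L(\log L)^{-200}$, then
\[
\frac{Q(\omega)}L\ge\Psi(\gamma)\log L+W(\gamma)+\int_\gamma\core(b,t)\,d\calH^1-o(1)
\]
as $L\to\infty$, uniformly in $\omega$.
\end{proposition}

\begin{proof}
Let $\lambda:=\log L$, $\ell:=L\lambda^{-42}$ and $R:=R_\ell\sim L\lambda^{-62}$. We may assume $Q(\omega)\le CL\lambda$, so that $\M(\omega)\le CL\lambda$.

\emph{Step 1: Large scales.} By duality, $\|k_s*\nu\|_{L^2}\le Cs^{-1/2}(1+L/s)\F_L(\nu)$. With \eqref{eq:compare} we get
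\[
\int_R^\infty\|f_s(\omega)-k_s*\mu_{L\gamma}\|_{L^2}^2\frac{ds}s\le C\,\frac{L^4\lambda^{-400}+L^2\lambda^2}{R^3}\le L\lambda^{-200}.
\]
By \eqref{eq:top}, $Q^{>R}(\omega)=L(\Psi(\gamma)\log(L/R)+W(\gamma)+o(1))$. It remains to prove that
\begin{equation}\label{eq:goal}
Q^{<R}(\omega)\ge L\int_\gamma\big(\psi\log R+\core\big)\,d\calH^1-o(L).
\end{equation}

\emph{Step 2: Cutting.} On each arc of $L\gamma$ we mark points $q_i$ at arclength distance $\ell$, with Burgers vectors $b_i$ and tangents $t_i$. Averaging over the offset, we can arrange that $\ell\sum_i\underline m_{\ell/2}(b_i,t_i)\ge L\int_\gamma\underline m_{\ell/2}$. We drop the points within $C\ell$ of a vertex, and those with $|\omega|(B_\ell(q_i))>\ell\lambda^4$. These are a fraction $O(\lambda^{-3})$ of all points. By monotone convergence, the remaining ones satisfy
\begin{equation}\label{eq:riemann}
\ell\sum_i\big(\psi\log R+\underline m_{\ell/2}\big)(b_i,t_i)\ge L\int_\gamma\big(\psi\log R+\core\big)\,d\calH^1-o(L).
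\end{equation}
By the maximal inequality in the radial variable, there are balls $B_i$ with center $q_i$ and diameter $\ell_i\in[\ell(1-\lambda^{-2}),\ell(1-\lambda^{-3})]$ such that
\begin{equation}\label{eq:shell}
|\omega|\big(\{x\in B_\ell(q_i):\operatorname{dist}(x,\partial B_i)\le\varrho\}\big)\le C\lambda^6\varrho\qquad\text{for all }\varrho>0 .
\end{equation}
The balls are disjoint. Let $\omega_i=(\mu_i,\rho_i)$ consist of the defects with midpoint in $B_i$. By \eqref{eq:kernel} and \eqref{eq:shell}, the absolute values of the interactions of $\omega_i$ with the other defects in $B_\ell(q_i)$ add up to at most $C\lambda^{12}R\le C\ell\lambda^{-8}$. All interactions over distances of at least $\ell/2$ add up to $o(L)$, by \eqref{eq:kernel} with large $N$. Since $Q^{<R}(\omega-\sum_i\omega_i)\ge0$,
\begin{equation}\label{eq:super}
Q^{<R}(\omega)\ge\sum_iQ^{<R}(\omega_i)-o(L).
\end{equation}

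\emph{Step 3: Closing.} Let $\sigma:=\ell\lambda^{-60}$. We replace $1_{B_i}$ by a cutoff function on the scale $\sigma$. By \eqref{eq:shell},
\begin{equation}\label{eq:close}
\F_\sigma(\mu_i-1_{B_i}\mu_{L\gamma})\le C\lambda^6\sigma+C\frac L\sigma\,\F_L(\mu-\mu_{L\gamma})\le C\ell\lambda^{-54}.
\end{equation}
Let $x,y$ be the dual lattice points nearest to the two points of $L\gamma\cap\partial B_i$, and let $\zeta:=\partial\mu_i-b_i(\delta_y-\delta_x)$. By \eqref{eq:shell}, $\M(\zeta)\le C\lambda^6$. If $\chi$ is $1$-Lipschitz, then mollifying it on the scale $\sigma$ changes $\langle\chi,\zeta\rangle$ by at most $C\lambda^6\sigma$. We apply \eqref{eq:close} to the gradient of the mollified function and obtain $|\langle\chi,\zeta\rangle|\le C\ell\lambda^{-54}$.

We use Kantorovich duality for each component of $\zeta$ in a basis of $\calB$. It matches the unit charges by at most $C\lambda^6$ lattice segments of total length at most $C\ell\lambda^{-54}$. Their sum $c_i$ has boundary $-\zeta$. A lattice segment of length $l\ge1$ has $Q^{<R}\le Cl\lambda$, so the triangle inequality gives $Q^{<R}(c_i)\le C\ell\lambda^{-47}$.

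The arc in $B_i$ differs from its tangent diameter by $O(\ell\lambda^{-42})$, both in $\F_\ell$ and at its endpoints. Hence a lattice translate of $\omega_i+c_i$ is an $\ell_i$-piece for $(b_i,t_i)$. Since $R\ge R_{\ell_i}$,
\[
Q^{<R}(\omega_i+c_i)\ge\ell\big(\psi\log R+\underline m_{\ell/2}\big)(b_i,t_i)-C\ell/\lambda .
\]
By the Cauchy--Schwarz inequality, $\sum_iQ^{<R}(\omega_i+c_i)\le\sum_iQ^{<R}(\omega_i)+o(L)$. Together with \eqref{eq:riemann} and \eqref{eq:super}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{prop:upper}
Let $\gamma$ be a stable network and $\kappa>0$. There is $C'$ such that for all large $L$ there is a defect field, supported within distance $C'$ of $L\gamma$, with $\mu$ closed, $\F_L(\mu-\mu_{L\gamma})\le C'$ and
\[
\frac{Q(\omega)}L\le\Psi(\gamma)\log L+W(\gamma)+\int_\gamma\core(b,t)\,d\calH^1+\kappa .
\]
\end{proposition}

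\begin{proof}
Fix a large $\ell_0$ and divide $\gamma$ into subarcs of length at most $h$. On each subarc $\Gamma$ let $G_h$ be the infimum of $\sup_\Gamma\val(\omega_0,t)$ over all $\omega_0$ that are $\ell$-pieces for every tangent of $\Gamma$, for some $\ell\ge\ell_0$. Being a piece is an open condition in $t$, so $\limsup_{h\to0}G_h\le\underline m_{\ell_0}\le\core$ pointwise. By compactness, $G_h\le C$ for small $h$. By Fatou's lemma we can fix $h$, and one piece for each subarc, such that the integral of their values over $\gamma$ is at most $\int_\gamma\core+\kappa/4$.

Let $\omega$ be the sum of the fields given by Lemma~\ref{lem:chain} for these subarcs. Since $\mu_\gamma$ is closed, so is $\mu$, and the short segments in (ii) cancel. Thus $\mu-\mu_{L\gamma}$ is a sum of $O(L)$ closed chains of bounded size. It follows that $\F_L(\mu-\mu_{L\gamma})\le C'$ and
\[
\|f_s(\omega)-k_s*\mu_{L\gamma}\|_{L^1}\le C'L,\qquad\|f_s(\omega)\|_{L^\infty}+\|k_s*\mu_{L\gamma}\|_{L^\infty}\le C'/s .
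\]
We take $R:=\sqrt L$. By \eqref{eq:top},
\[
Q^{>R}(\omega)\le L\Big(\Psi(\gamma)\log\frac LR+W(\gamma)\Big)+C'\sqrt L .
\]
Distinct subarcs meet only with distinct outgoing tangents. By (i) and \eqref{eq:kernel}, their interactions in $Q^{<R}$ are therefore at most $C'R$. By (iii),
\[
Q^{<R}(\omega)\le L\Big(\Psi(\gamma)\log R+\int_\gamma\core\,d\calH^1+\frac\kappa4+C(\log\ell_0)^{-4}\Big)+C'\sqrt L .
\]
We add the two estimates. The assertion follows if first $\ell_0$ and then $L$ is large.
\end{proof}

\end{document}
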